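\documentclass[a4paper,reqno]{amsart}

\usepackage{amsthm,amssymb,amsmath,mathtools}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\U}{U}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}

\title[Right Noetherian semigroup algebras]{Right Noetherian semigroup algebras and $1$-cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hotzel asked whether a semigroup with the ascending chain condition on right congruences has to be finitely generated. We prove that it does. In particular, every right Noetherian semigroup algebra is finitely generated. We also prove that a right Noetherian algebra defined by homogeneous semigroup relations has finite Gelfand-Kirillov dimension and satisfies a polynomial identity. The second property was known only under the assumption of the first. The method has a parallel in the structure monoids of set-theoretic solutions of the Yang-Baxter equation, which are studied through a $1$-cocycle with values in an additive monoid. We show that the chain condition alone produces a $1$-cocycle of this kind on every cancellative monoid that is not a group. As a further application, we describe all cancellative monoids with a polycyclic-by-finite unit group and a right Noetherian algebra.
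\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $S$ be a semigroup and let $K$ be a field. An equivalence relation $\rho$ on $S$ is called a right congruence if $(a,b)\in\rho$ implies $(as,bs)\in\rho$ for all $s\in S$. The semigroup $S$ is said to be \emph{right noetherian} if it satisfies the ascending chain condition on right congruences. The differences $a-b$, with $(a,b)\in\rho$, span a right ideal of the semigroup algebra $K[S]$, and this right ideal determines $\rho$. Hence $S$ is right noetherian whenever the algebra $K[S]$ is right Noetherian.

A group is right noetherian precisely when all its subgroups are finitely generated. Budach \cite{Budach} proved that commutative noetherian semigroups are finitely generated. In \cite{Hotzel}, Hotzel asked whether \emph{every} right noetherian semigroup is finitely generated, and he showed that this holds for weakly periodic semigroups. The problem was pursued by Kozhukhov \cite{Kozhukhov} and by Miller and Ru\v{s}kuc \cite{MillerRuskuc}, who record it as open. Its special case for right Noetherian algebras $K[S]$ is one of the basic questions on semigroup algebras, see \cite{OknBook,JOBook,OknSurvey}. That case has been settled under each of the following extra assumptions: $K[S]$ also is left Noetherian, $K[S]$ satisfies a polynomial identity, $K[S]$ has finite Gelfand-Kirillov dimension, or $S$ embeds in a polycyclic-by-finite group. Proofs can be found in the monograph of Jespers and Okni\'nski \cite{JOBook}.

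A second problem concerns growth. Stephenson and Zhang \cite{SZ} showed that a connected graded right Noetherian algebra has subexponential growth, which leads to the question whether its Gelfand-Kirillov dimension must be finite. For algebras defined by homogeneous semigroup relations, Gateva-Ivanova, Jespers and Okni\'nski \cite{GJO} proved that a right Noetherian algebra of finite Gelfand-Kirillov dimension satisfies a polynomial identity. Their proof needs the assumption on the growth, and to our knowledge it has not been removed.

The best known Noetherian algebras of this type come from set-theoretic solutions $(X,r)$ of the Yang-Baxter equation. For involutive non-degenerate solutions, Gateva-Ivanova and Van den Bergh \cite{GIVdB} and Etingof, Schedler and Soloviev \cite{ESS} related the structure monoid $M(X,r)$ to a free abelian monoid by a bijective $1$-cocycle. Colazzo, Jespers, Van Antwerpen and Verwimp \cite{CJVV} organized the left non-degenerate case around the notion of a YB-semitruss. Here the monoid $(M(X,r),\circ)$ carries a second operation $+$, subject to the rules
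\begin{equation}\label{eq:semitruss}
a\circ b=a+\lambda_a(b)\qquad\text{and}\qquad a+b=b+\sigma_b(a).
\end{equation}
The first rule says that the identity map is a $1$-cocycle onto an additive monoid, in which left divisibility is easier to control. With the second rule one splits off powers of the generators and builds an ideal chain whose factors are finite sums of commutative one-sided ideals. In this way it is proved in \cite{CJVV} that the structure algebra of a finite left non-degenerate solution with bijective diagonal map is left Noetherian and satisfies a polynomial identity (see \cite{CJKV} for later developments).

The aim of this paper is to solve Hotzel's problem, and to solve the growth problem for algebras defined by semigroup relations. For this we start from the chain condition and construct a $1$-cocycle with values in an additive monoid. This cocycle bounds how often a left divisor can be split off, and it leads to an ideal chain whose factors are finite sums of one-sided ideals that satisfy a polynomial identity.

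The paper is organized as follows. In Section~\ref{sec:cancellative} we deal with cancellative monoids. We single out certain subsets of the group of quotients, called walls, and assign to an element of the monoid the sum of the walls that separate it from the identity. This gives the following analogue of the first rule in \eqref{eq:semitruss} (Theorem~\ref{thm:cocycle}).

\begin{thmx}\label{thmA}
Let $S$ be a cancellative right noetherian monoid that is not a group, and let $G$ be its group of right quotients. Then there exist a set $W$, an action $\lambda$ of $G$ on $W$, and a non-zero map $\pi$ from $S$ to the free abelian monoid with basis $W$, such that
\[
\pi(ab)=\pi(a)+\lambda_a(\pi(b))\qquad\text{for all }a,b\in S.
\]
\end{thmx}

For the structure monoid of a finite involutive non-degenerate solution, $\pi$ refines the usual bijective $1$-cocycle. In general, the stabilizer of a wall is a subgroup of codimension one that comes from a smaller monoid. The algebraic torus theorem of Dunwoody and Swenson \cite{DS} then allows us to prove by induction that $G$ is polycyclic-by-finite as soon as the unit group of $S$ is. Consequently, the description obtained by Jespers and Okni\'nski \cite{JO1999,JO2001} for submonoids of polycyclic-by-finite groups holds under an assumption on the units only (Theorem~\ref{thm:cancellative}).

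\begin{thmx}\label{thmB}
Let $S$ be a cancellative monoid with a polycyclic-by-finite unit group. The following conditions are equivalent.
\begin{enumerate}
\item $K[S]$ is right Noetherian.
\item $S$ is right noetherian.
\item $S$ has a polycyclic-by-finite group of quotients, which contains a normal subgroup $N$ of finite index such that $[N,N]\subseteq S$ and $S\cap N$ is finitely generated.
\item $K[S]$ is left Noetherian.
\end{enumerate}
\end{thmx}

In Section~\ref{sec:generation} we pass to arbitrary semigroups. The injective endomorphisms of a principal right ideal turn out to form a cancellative right noetherian monoid. Applying Theorem~\ref{thmA} to this monoid, we answer Hotzel's question (Theorem~\ref{thm:hotzel}). The proof is elementary and does not use Theorem~\ref{thmB}.

\begin{thmx}\label{thmC}
Every right noetherian semigroup is finitely generated. In particular, if $K[S]$ is right Noetherian, then $S$ is finitely generated.
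\end{thmx}

Finally, in Section~\ref{sec:algebra}, we combine Theorems~\ref{thmB} and~\ref{thmC} with the ideal chain argument of \cite{CJVV} (Theorem~\ref{thm:PI} and Corollary~\ref{cor:graded}). Recall that two elements of a semigroup lie in the same $\mathcal{R}$-class if they generate the same right ideal.

\begin{thmx}\label{thmD}
Let $S$ be a right noetherian semigroup with finite $\mathcal{R}$-classes. Then $K[S]$ satisfies a polynomial identity and has finite Gelfand-Kirillov dimension.

In particular, these conclusions hold for every right or left Noetherian algebra that is defined by finitely many generators and by homogeneous semigroup relations.
\end{thmx}

Several tools are borrowed from other areas. Counting separating walls, and the link with subgroups of codimension one, are standard in geometric group theory \cite{Sageev,Cornulier}. The use of Krull dimension and of maximal annihilators is modelled on the theory of Noetherian rings \cite{McR}. What is specific to this paper is the construction of the walls from the chain condition.

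\section{Cancellative monoids and $1$-cocycles}\label{sec_cancellative}\label{sec:cancellative}

We write $\N$ for the non-negative integers and $\U(S)$ for the unit group of a monoid $S$. Collapsing a right ideal to a single class gives a right congruence. Therefore a right noetherian monoid satisfies the ascending chain condition on right ideals.

The first part of the following lemma is well known, see \cite{JOBook}. It says that the second rule in \eqref{eq:semitruss} always holds for a suitable power of $a$.

\begin{lemma}\label{lem:ore}
Let $S$ be a cancellative monoid that satisfies the ascending chain condition on right ideals.
\begin{enumerate}
\item For all $a,b\in S$ there exists $k\geq 1$ such that $a^kb\in bS$. In particular, $S$ has a group of right quotients $G=SS^{-1}$.
\item If $S$ is right noetherian, then $G$ satisfies the ascending chain condition on subgroups.
\end{enumerate}
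\end{lemma}

\begin{proof}
(1) The right ideal $\bigcup_{n\geq0}a^nbS$ is finitely generated. So $a^jb\in a^ibS$ for some $i<j$, and thus $a^{j-i}b\in bS$. Hence $aS\cap bS\neq\emptyset$, which is the right Ore condition.

(2) A subgroup $H$ of $G$ defines the right congruence $\{(a,b)\in S^2\mid ab^{-1}\in H\}$. This assignment preserves inclusions, and it is injective because $G=SS^{-1}$.
\end{proof}

For inductive arguments it is convenient to retain only these consequences.

\begin{definition}
A cancellative monoid $S$ is said to be \emph{admissible} if it satisfies the ascending chain condition on right ideals and its group of right quotients satisfies the ascending chain condition on subgroups.
\end{definition}

So, cancellative right noetherian monoids are admissible.

\subsection{Divisibility and Krull dimension}\hfill

Let $(P,\leq)$ be a quasi-ordered set. A subset $D$ is a \emph{lower set} if $p\leq q$ and $q\in D$ imply $p\in D$. The complements of the lower sets are the upper sets. One says that $P$ is \emph{well-quasi-ordered} if it satisfies the descending chain condition on lower sets. This property passes to subsets.

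For such a set $P$, the lattice of upper sets satisfies the ascending chain condition, and hence it has a deviation (or Krull dimension) \cite[Section~6.1]{McR}. We denote this by $\dim P$. Explicitly, $\dim\emptyset=-1$ and, for an ordinal $\alpha\geq0$, one has $\dim P\leq\alpha$ if and only if every chain $D_0\subseteq D_1\subseteq\cdots$ of lower sets of $P$ satisfies
\begin{equation}\label{eq:dim}
\dim(D_{n+1}\setminus D_n)<\alpha\quad\text{for all but finitely many }n.
\end{equation}
Subsets always carry the induced order. For subsets $P$ and $Q$ of a well-quasi-ordered set we have
\begin{equation}\label{eq:union}
\dim(P\cup Q)=\max\{\dim P,\dim Q\}.
\end{equation}
Both inequalities follow from \eqref{eq:dim} by transfinite induction. For one of them, extend the lower sets of $P$ to the lower sets of $P\cup Q$ that they generate. For the other, intersect the lower sets of $P\cup Q$ with $P$ and with $Q$.

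Now let $S$ be an admissible monoid with group of right quotients $G$. For $g,h\in G$, put
\[
g\leq h\quad\text{if and only if}\quad h\in gS.
\]
This quasi-order is invariant under left multiplication. Because $G=SS^{-1}$, any two elements of $G$ have an upper bound. The non-empty upper sets of $S$ are its right ideals. Hence $S$, and each translate $gS$, is well-quasi-ordered.

\begin{lemma}\label{lem:drop}
Let $S$ be an admissible monoid with group of right quotients $G$.
\begin{enumerate}
\item If $x\in S\setminus\U(S)$, then $0\leq\dim(S\setminus xS)<\dim S$.
\item If $H$ is a subgroup of $G$, then $T=S\cap H$ is admissible, and its own divisibility order is the one induced from $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $S\setminus xS$ contains $1$. The lower sets $S\setminus x^nS$ form an ascending chain, and the successive differences $x^n(S\setminus xS)$ are all isomorphic to $S\setminus xS$. Now apply \eqref{eq:dim} with $\alpha=\dim S$.

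(2) For $t,t'\in T$ we have $t^{-1}t'\in S$ if and only if $t^{-1}t'\in T$. So the two orders agree, and $T$ is well-quasi-ordered. By Lemma~\ref{lem:ore}, $T$ has a group of right quotients, and this is a subgroup of $G$.
\end{proof}

\subsection{Walls and the associated cocycle}\hfill

In this subsection $S$ is an admissible monoid that is not a group. Its group of quotients $G$ is finitely generated. So we can fix $x_1,\ldots,x_m\in S$ that generate $G$ as a group. These elements are not all units of $S$. Hence the ordinal
\[
\beta=\max_{1\leq i\leq m}\dim(S\setminus x_iS)
\]
is at least $0$.

A non-empty subset of $G$ is \emph{directed} if it contains an upper bound for any two of its elements. Note that a directed set that is covered by finitely many lower sets is contained in one of them. For a directed lower set $E$ of $G$, put
\[
\kappa(E)=\min_{g\in E}\dim(E\cap gS).
\]
Then $\kappa(hE)=\kappa(E)$ for all $h\in G$.

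\begin{definition}
A \emph{wall} is a directed lower set $E$ of $G$ such that $E\neq G$ and $\kappa(E)=\beta$. A wall \emph{separates} two elements of $G$ if it contains exactly one of them. The set of all walls is denoted by $W$.
\end{definition}

The group $G$ acts on $W$ by $\lambda_g(E)=gE$.

\begin{lemma}\label{lem:walls}
The following properties hold.
\begin{enumerate}
\item For some $i$ there exists a wall that separates $1$ and $x_i$.
\item Any two elements of $G$ are separated by only finitely many walls.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $i$ with $\dim(S\setminus x_iS)=\beta$. Among the lower sets of $S$ that are contained in $S\setminus x_iS$ and have dimension $\beta$, let $D$ be a minimal one. Then $D$ is non-empty, so $1\in D$. For $g\in D$, the lower set $D\setminus gS$ is properly contained in $D$. Hence, by minimality and \eqref{eq:union},
\[
\dim(D\setminus gS)<\beta\qquad\text{and}\qquad\dim(D\cap gS)=\beta .
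\]
If $g,h\in D$ had no upper bound in $D$, then $D=(D\setminus gS)\cup(D\setminus hS)$, in contradiction with \eqref{eq:union}. So $D$ is directed.

Put $E=DS^{-1}$. This is a directed lower set of $G$ with $E\cap S=D$. In particular, $1\in E$, $x_i\notin E$ and $\kappa(E)\leq\beta$. Any $g\in E$ lies below some $g'\in D$, and then $\dim(E\cap gS)\geq\dim(D\cap g'S)=\beta$. Therefore $E$ is a wall.

(2) Suppose first that infinitely many walls separate $1$ and $x_i$. Such a wall $E$ contains $1$ and does not contain $x_i$. So $E\cap S$ is a directed lower set of $S\setminus x_iS$. Moreover $E=(E\cap S)S^{-1}$, and thus distinct walls give distinct lower sets. Choose recursively distinct walls $E_1,E_2,\ldots$ separating $1$ and $x_i$, in such a way that $E_n\cap S$ is minimal among the walls not chosen before. Then $E_n\cap S\not\subseteq E_j$ for $j<n$. As $E_n\cap S$ is directed, it contains an element $g_n$ that lies outside $E_1\cup\cdots\cup E_{n-1}$.

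Put $D_n=S\cap(E_1\cup\cdots\cup E_n)$. These sets form an ascending chain of lower sets of $S\setminus x_iS$, and
\[
E_n\cap g_nS\subseteq D_n\setminus D_{n-1}.
\]
Hence $\dim(D_n\setminus D_{n-1})\geq\kappa(E_n)=\beta$ for all $n\geq2$. Since $\dim(S\setminus x_iS)\leq\beta$, this contradicts \eqref{eq:dim}.

So only finitely many walls separate $1$ and $x_i$. By translation, the same holds for $g$ and $gx_i^{\pm1}$, for every $g\in G$. Any two elements of $G$ are joined by a finite sequence of such steps, and a wall that separates the end points separates two consecutive terms. The result follows.
\end{proof}

Let $\Z W$ be the free abelian group with basis $W$, and extend the action $\lambda$ linearly to $\Z W$. Write $\chi_E\colon G\to\{0,1\}$ for the characteristic function of $E$. By Lemma~\ref{lem:walls}, we may define
\[
\pi\colon G\to\Z W,\qquad \pi(g)=\sum_{E\in W}\bigl(\chi_E(1)-\chi_E(g)\bigr)E .
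\]
Let $v(g)\in\Z$ be the sum of the coefficients of $\pi(g)$.

\begin{theorem}\label{thm:cocycle}
Let $S$ be an admissible monoid that is not a group. Then
\begin{equation}\label{eq:cocycle}
\pi(gh)=\pi(g)+\lambda_g(\pi(h))\qquad\text{for all }g,h\in G.
\end{equation}
For $s\in S$, all coefficients of $\pi(s)$ are non-negative, and $\pi(s)\neq0$ for some $s\in S$. In particular, $v\colon G\to\Z$ is a homomorphism such that $v(S)\subseteq\N$ and $v(S)\neq\{0\}$.
\end{theorem}

\begin{proof}
Since $\chi_{gE}(gh)=\chi_E(h)$, we have
\[
\lambda_g(\pi(h))=\sum_{E\in W}\bigl(\chi_E(g)-\chi_E(gh)\bigr)E,
\]
and \eqref{eq:cocycle} follows. If $s\in S$ then $1\leq s$, and thus $\chi_E(s)\leq\chi_E(1)$ for every wall $E$. By Lemma~\ref{lem:walls}(1), $\pi(x_i)\neq0$ for some $i$. Finally, $\lambda_g$ preserves the sum of the coefficients, so \eqref{eq:cocycle} yields $v(gh)=v(g)+v(h)$.
\end{proof}

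This proves Theorem~\ref{thmA}. The next example explains the relation with \eqref{eq:semitruss}.

\begin{example}
Let $(X,r)$ be a finite involutive non-degenerate solution of the Yang-Baxter equation, and let $S=M(X,r)$, with the elements of $X$ as generators. The additive structure identifies $S$ with $\N^X$, the group $G$ with $\Z^X$, and $\leq$ with the coordinatewise order. The directed lower sets are the sets $\{u\mid u\leq w\}$ with $w\in(\Z\cup\{\infty\})^X$, and $\kappa$ counts the infinite entries of $w$. Hence $\beta=|X|-1$ and the walls are the half-spaces $E_{x,j}=\{u\mid u_x\leq j\}$. For $u\in\N^X$ we get
\[
\pi(u)=\sum_{x\in X}\ \sum_{0\leq j<u_x}E_{x,j}.
\]
The substitution $E_{x,j}\mapsto x$ turns $\pi$ into the bijective $1$-cocycle of \cite{GIVdB,ESS}.
\end{example}

\begin{corollary}\label{cor:fg}
Every admissible monoid is finitely generated.
\end{corollary}

\begin{proof}
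We use transfinite induction on $\dim S$. If $S$ is a group, the statement is clear. Otherwise, let $v$ be as in Theorem~\ref{thm:cocycle}, and choose $x\in S$ with $v(x)>0$. The monoid $F=S\cap\ker v$ is contained in $S\setminus xS$. By Lemma~\ref{lem:drop}, it is admissible and $\dim F<\dim S$. So $F$ is finitely generated. The right ideal $S\setminus F$ is of the form $b_1S\cup\cdots\cup b_nS$, with all $v(b_j)>0$. An induction on $v(s)$ shows that each $s\in S$ belongs to the monoid generated by $F$ and $b_1,\ldots,b_n$.
\end{proof}

\subsection{The group of quotients}\hfill

A subgroup $H$ of a finitely generated group $G$ has \emph{codimension one} if the Schreier graph of the cosets $Hg$, with respect to a finite generating set, has more than one end. This means that its vertices can be divided into two infinite sets that are joined by only finitely many edges.

\begin{proposition}\label{prop:codim}
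Let $S$ be an admissible monoid that is not a group. Then its group of right quotients $G$ has a subgroup $H$ of codimension one such that $T=S\cap H$ satisfies $H=TT^{-1}$ and $\dim T<\dim S$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:fg}, the monoid $S$ has a finite generating set $Y$. Let $E$ be a wall and let $H=\{h\in G\mid hE=E\}$ be its stabilizer. Consider the boundary
\[
B=\{g\in E\mid gy\notin E\text{ for some }y\in Y\}.
\]
Clearly $HB=B$. If $g\in B$, then the wall $g^{-1}E$ separates $1$ from an element of $Y$. By Lemma~\ref{lem:walls} there are only finitely many such walls. Since $g^{-1}E$ determines the coset $Hg$, we obtain that
\begin{equation}\label{eq:boundary}
B=Hp_1\cup\cdots\cup Hp_r
\end{equation}
for some $p_1,\ldots,p_r\in B$.

Let $g\in E$. An upper bound of $g$ and of an element of $G\setminus E$ is of the form $gy_1\cdots y_l$, with $y_j\in Y$, and it does not belong to $E$. The last term of the sequence $g,gy_1,gy_1y_2,\ldots$ that belongs to $E$ is an element of $B$. Hence $E=BS^{-1}$ is the union of the lower sets $Hp_jS^{-1}$. As $E$ is directed, $E=HpS^{-1}$ for some $p\in B$. Replacing $E$ by $p^{-1}E$, and $H$ by $p^{-1}Hp$, we may assume that
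\[
E=HS^{-1}\qquad\text{and}\qquad y\notin E\ \text{ for some }y\in Y.
\]

Let $h\in H$. The elements $1$ and $h$ have an upper bound in $E$, and thus they have an upper bound $h'\in H$. Then $h'$ and $h^{-1}h'$ belong to $T$. This shows that $H=TT^{-1}$. Furthermore $T\subseteq E\cap S\subseteq S\setminus yS$, so $\dim T<\dim S$ by Lemma~\ref{lem:drop}.

Finally, $E$ is a union of cosets $Hg$. Consider the Schreier graph with respect to $Y$. As $E$ is a lower set, every edge between $E$ and its complement starts at a coset contained in $B$. By \eqref{eq:boundary}, there are finitely many such edges. We have $y^n\in E$ if and only if $n\leq0$. Hence the walls $y^{-n}E$, with $n\in\Z$, are distinct, and so are the cosets $Hy^n$. Infinitely many of these lie in $E$, and infinitely many lie outside $E$. Therefore $H$ has codimension one.
\end{proof}

We need two known results. The first one is the algebraic torus theorem. For finite $H$ it follows from Stallings' theorem on ends of groups.

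\begin{theorem}[Dunwoody and Swenson \cite{DS}]\label{thm:DS}
Let $G$ be a finitely generated group with a polycyclic-by-finite subgroup $H$ of codimension one. Then $G$ is polycyclic-by-finite, or $G$ has a non-elementary Fuchsian quotient, or $G$ splits, as a non-trivial amalgamated product or as an HNN extension, over a polycyclic-by-finite subgroup.
\end{theorem}

\begin{theorem}[Jespers and Okni\'nski \cite{JO1999,JO2001}, see also {\cite[Chapter~4]{JOBook}}]\label{thm:JO}
For a submonoid $S$ of a polycyclic-by-finite group, the following conditions are equivalent: $S$ satisfies the ascending chain condition on right ideals; $K[S]$ is right Noetherian; $K[S]$ is left Noetherian; $S$ has a group of quotients that contains a normal subgroup $N$ of finite index such that $[N,N]\subseteq S$ and $S\cap N$ is finitely generated.
\end{theorem}

\begin{proposition}\label{prop:polycyclic}
Let $S$ be an admissible monoid. If $\U(S)$ is polycyclic-by-finite, then so is the group of right quotients $G$ of $S$.
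\end{proposition}

\begin{proof}
Again we use transfinite induction on $\dim S$. We may assume that $S$ is not a group. Let $H$ and $T$ be as in Proposition~\ref{prop:codim}. Then $T$ is admissible and $\U(T)\subseteq\U(S)$. By the induction hypothesis, $H=TT^{-1}$ is polycyclic-by-finite. So Theorem~\ref{thm:DS} applies to $G$.

Because of the ascending chain condition on subgroups, $G$ has no free subgroup of rank two. This rules out a non-elementary Fuchsian quotient. It remains to consider a splitting of $G$ over a polycyclic-by-finite subgroup $L$.

If $G=A*_LA'$, then the absence of free subgroups forces $[A:L]=[A':L]=2$. In this case $L$ is normal and $G/L$ is infinite dihedral. If $G$ is an HNN extension, then for the same reason it is an ascending one. So we may assume that $G=\langle L,t\rangle$ with $tLt^{-1}\subseteq L$. The ascending chain of subgroups $t^{-n}Lt^n$ stabilizes. Hence $L$ is normal and $G/L$ is cyclic. In both cases $G$ is polycyclic-by-finite.
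\end{proof}

We can now prove Theorem~\ref{thmB}, with an addition that is needed in Section~\ref{sec:algebra}.

\begin{theorem}\label{thm:cancellative}
Let $S$ be a cancellative monoid such that $\U(S)$ is polycyclic-by-finite. Then conditions \textup{(1)--(4)} of Theorem~\ref{thmB} are equivalent. If they hold and $\U(S)$ is finite, then the group of quotients of $S$ is abelian-by-finite.
\end{theorem}

\begin{proof}
We already know that (1) implies (2). If (2) holds, then $S$ is admissible, and by Proposition~\ref{prop:polycyclic} it embeds in a polycyclic-by-finite group. So Theorem~\ref{thm:JO} gives (3). The same theorem shows that (3) implies (1) and (4). If (4) holds, then the opposite monoid of $S$ is right noetherian. Hence $S$ again embeds in a polycyclic-by-finite group, and (1) follows from Theorem~\ref{thm:JO}.

For the last statement, note that the group $[N,N]$ is contained in $S$, and thus in $\U(S)$. So $N$ is a finitely generated group with a finite commutator subgroup. The centre of such a group has finite index.
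\end{proof}

\section{Finite generation of right noetherian semigroups}\label{sec:generation}

The aim of this section is to prove the following result.

\begin{theorem}\label{thm:hotzel}
Every right noetherian semigroup is finitely generated.
\end{theorem}

Adjoining a new identity $1$ and a new zero $0$ to a semigroup $S$ preserves the ascending chain condition on right congruences. Indeed, in an ascending chain the restrictions to $S$ become constant, and from then on the chain can increase at most twice. Furthermore, $S$ is finitely generated if the enlarged monoid is. So, throughout this section, $S$ denotes a right noetherian monoid with a zero element.

If $J$ is an ideal of $S$, then the Rees quotient $S/J$ also is right noetherian. A \emph{congruence} on a right ideal $M$ is an equivalence relation on $M$ that is compatible with right multiplication by $S$. If $M=aS$, then the congruences on $M$ correspond, via $s\mapsto as$, to the right congruences on $S$ that contain
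\[
\rho_a=\{(s,t)\in S^2\mid as=at\}.
\]
Hence $aS$ satisfies the ascending chain condition on congruences.

\subsection{Injective endomorphisms of a principal right ideal}\hfill

Let $0\neq a\in S$ and $M=aS$. By $\E(a)$ we denote the monoid, under composition, of all injective maps $f\colon M\to M$ such that $f(ms)=f(m)s$ for $m\in M$ and $s\in S$. Such a map fixes $0$ and is determined by $f(a)$.

\begin{lemma}\label{lem:endo}
Let $0\neq a\in S$, $M=aS$ and $\E=\E(a)$.
\begin{enumerate}
\item For $f,g\in\E$, one has $f(a)\in g(M)$ if and only if $f\in g\E$.
\item $\E$ is right noetherian.
\item $\E$ is cancellative.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $f(a)\in g(M)$ then $f(M)\subseteq g(M)$, and the map $g^{-1}f$ belongs to $\E$. The converse is clear.

(2) Let $\rho$ be a right congruence on $\E$. Let $\widetilde\rho$ be the equivalence relation on $M$ generated by the pairs $(f(m),g(m))$, with $(f,g)\in\rho$ and $m\in M$. This is a congruence on $M$. Suppose that $h\in\E$ and $h(a)=f(m)$ for such a pair. By (1), $h=fk$ with $k\in\E$. As $f$ is injective, $m=k(a)$. So $g(m)=(gk)(a)$, and $(h,gk)\in\rho$. By induction on the length of a connecting sequence we get
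\[
\rho=\{(h,h')\in\E^2\mid(h(a),h'(a))\in\widetilde\rho\,\}.
\]
Hence a strictly ascending chain of right congruences on $\E$ would give a strictly ascending chain of congruences on $M$.

(3) Left cancellativity follows from injectivity. Suppose that $f,g,d\in\E$ are such that $f\neq g$ and $fd=gd$. Put $c=fd$. For $n\geq1$, let $\theta_n$ be the right congruence on $\E$ generated by the pairs $(c^kf,c^kg)$, with $0\leq k<n$. So $\theta_n$ is the equivalence relation generated by the pairs
\[
(c^kfs,c^kgs),\qquad 0\leq k<n,\quad s\in\E.
\]
If $c^kfs\in c^n\E$, then $fs\in c\E=fd\E$. Hence $s\in d\E$, and the two entries of the pair are equal. Since also $c=gd$, the same holds if $c^kgs\in c^n\E$. Therefore each element of $c^n\E$ forms a $\theta_n$-class by itself. However, $c^nf$ and $c^ng$ are distinct elements of $c^n\E$ that are $\theta_{n+1}$-related. Thus $\theta_1\subsetneq\theta_2\subsetneq\cdots$, in contradiction with (2).
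\end{proof}

The chain in the last part of the proof is modelled on the example in \cite[Section~5]{CJVV} of a derived monoid whose algebra is not right Noetherian.

Next we find principal right ideals on which $S$ acts by injective maps. We say that $a\in S$ is \emph{critical} if, for every $x\in S$, the map $aS\to S$, $m\mapsto xm$, is either zero or injective.

\begin{lemma}\label{lem:critical}
If $S\neq\{0\}$, then the critical elements form a non-zero ideal of $S$.
\end{lemma}

\begin{proof}
Choose $a\neq0$ such that $\rho_a$ is maximal in $\{\rho_b\mid 0\neq b\in S\}$. If $xa\neq0$ then $\rho_{xa}\supseteq\rho_a$, and thus equality holds. This means that $x$ acts injectively on $aS$. So $a$ is critical.

Let $a$ be any critical element and let $y\in S$. As $ayS\subseteq aS$, the element $ay$ is critical. If $xy$ acts as zero (respectively injectively) on $aS$, then $x$ acts as zero (respectively injectively) on $yaS$. So $ya$ is critical as well.
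\end{proof}

Let $a\neq0$ be critical and $M=aS$. For $c\in M$ we write
\[
\ell_c\colon M\to M,\qquad \ell_c(m)=cm .
\]
Then $\ell_c=0$ if $ca=0$, and $\ell_c\in\E(a)$ if $ca\neq0$.

\subsection{Minimal counterexamples}\hfill

Suppose that $S$ is not finitely generated. Then there is an ideal $I$ that is maximal with the property that $S/I$ is not finitely generated. Replacing $S$ by $S/I$, we obtain a right noetherian monoid with zero that is not finitely generated and that has the following property:
\begin{equation}\label{eq:minimal}
\parbox{0.8\textwidth}{for every non-zero ideal $J$, the set $S\setminus J$ is contained in a finitely generated submonoid of $S$.}
\end{equation}
We call such a monoid a \emph{minimal counterexample}.

\begin{lemma}\label{lem:minimal}
Let $S$ be a minimal counterexample.
\begin{enumerate}
\item If $u,u'\in S$ are non-zero, then $uSu'\neq\{0\}$.
\item For every non-zero ideal $J$ there exist $q\in J$ and $b,t\in S$ with $b=qbt\neq0$.
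\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be a non-zero ideal, and write $J=b_1S\cup\cdots\cup b_nS$. By \eqref{eq:minimal}, there is a finitely generated submonoid $T$ that contains $S\setminus J$, $0$ and $b_1,\ldots,b_n$.

(1) Suppose that $uSu'=\{0\}$. Take $J=SuS$ and $J'=Su'S$, so that $JJ'=\{0\}$. We may enlarge $T$ so that it also contains $S\setminus J'$. An element of $J$ is of the form $b_is$. If $s\notin J'$ then $b_is\in T$, and if $s\in J'$ then $b_is=0$. Hence $S=T$, a contradiction.

(2) Choose $s_0\in S\setminus T$. Then $s_0\in J$, so $s_0=b_{i_1}s_1$ for some $i_1$ and $s_1$, and necessarily $s_1\notin T$. Repeating this, we obtain elements $s_k\in S\setminus T$ such that $s_{k-1}=b_{i_k}s_k$ for all $k\geq1$. The right ideal $\bigcup_ks_kS$ is finitely generated. So $s_l=s_kt$ for some $k<l$ and $t\in S$. With $q=b_{i_{k+1}}\cdots b_{i_l}\in J$ we get $s_k=qs_l=qs_kt$. As $s_k\notin T$, we have $s_k\neq0$.
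\end{proof}

The equality $b=qbt$ allows us to split off arbitrarily high powers of $q$ from $b$. The cocycle shows that this is impossible for a suitable ideal $J$, unless $\E(a)$ is a group.

\begin{lemma}\label{lem:group}
Let $S$ be a minimal counterexample and let $a\neq0$ be a critical element. Then $\E(a)$ is a group.
\end{lemma}

\begin{proof}
Put $M=aS$ and $\E=\E(a)$, and suppose that $\E$ is not a group. By Lemma~\ref{lem:endo} and Lemma~\ref{lem:ore}, $\E$ is admissible. So Theorem~\ref{thm:cocycle} provides a homomorphism $v\colon\E\to\N$ and an element $f\in\E$ with $v(f)\geq1$. Put $w=f(a)$. Then $w\neq0$ and $wS=f(M)\subseteq M$.

Apply Lemma~\ref{lem:minimal}(2) to the ideal $SwS$. We get $x,y,b,t\in S$ with $b=xwybt\neq0$. Put
\[
c=wyx\qquad\text{and}\qquad z=wyb .
\]
These elements belong to $wS$. We have $z\neq0$, because $b=xzt$. Moreover,
\[
z=wy(xwybt)=czt .
\]
In particular $cz\neq0$, and thus $\ell_c\in\E$. Since $\ell_c(a)=ca\in f(M)$, Lemma~\ref{lem:endo}(1) gives $\ell_c\in f\E$. Hence $v(\ell_c)\geq1$.

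By Lemma~\ref{lem:minimal}(1), there exists $d\in zS$ with $da\neq0$. So $\ell_d\in\E$. For every $k\geq1$ we have $z=c^kzt^k$, and thus
\[
\ell_d(a)=da\in zS\subseteq c^kM=\ell_c^k(M).
\]
Again by Lemma~\ref{lem:endo}(1), $\ell_d\in\ell_c^k\E$. It follows that $v(\ell_d)\geq k$ for all $k$, a contradiction.
\end{proof}

In the remaining case $aS$ is a $0$-minimal right ideal. This is close to the situation treated by Hotzel \cite{Hotzel}, and we give a direct argument.

\begin{proof}[Proof of Theorem~\ref{thm:hotzel}]
Suppose that the statement is false, and let $S$ be a minimal counterexample. By Lemma~\ref{lem:critical}, there is a critical element $a\neq0$. Put $M=aS$. By Lemma~\ref{lem:group}, $\Gamma=\E(a)$ is a group. It is right noetherian, and hence it is finitely generated as a monoid. By Lemma~\ref{lem:minimal}(1), there exists $c\in M$ with $ca\neq0$, so that $\ell_c\in\Gamma$. For $\gamma\in\Gamma$ we have $\gamma\ell_c=\ell_{\gamma(c)}$. Therefore each element of $\Gamma$ is left multiplication by an element of $M$. Choose $c_1,\ldots,c_p\in M$ such that $\ell_{c_1},\ldots,\ell_{c_p}$ generate $\Gamma$ as a monoid.

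The ideal $J=SaS$ is finitely generated as a right ideal. So
\[
J=x_1M\cup\cdots\cup x_nM
\]
for some $x_1,\ldots,x_n\in S$. Let $T$ be a finitely generated submonoid of $S$ that contains $S\setminus J$, $0$, and all $x_i$ and $c_j$. Then $S=T\cup J$.

If $M=\Gamma(F)T$ for a finite subset $F$ of $M$, then $M$, and hence $J$, is contained in the monoid generated by $T$ and $F$. This is impossible, as $S$ is not finitely generated. Consequently, there is a strictly ascending chain
\[
M_1\subsetneq M_2\subsetneq\cdots
\]
of subsets of $M$ that are stable under $\Gamma$ and under right multiplication by $T$.

For $m\in M$, put
\[
\tau(m)=\{i\mid 1\leq i\leq n,\ mx_ia\neq0\}.
\]
This set depends only on the orbit $\Gamma(m)$. We claim that
\begin{equation}\label{eq:pattern}
\tau(m)=\tau(m')\quad\text{implies}\quad\Gamma(mj)=\Gamma(m'j)\ \text{ for all }j\in J.
\end{equation}
Indeed, write $j=x_iu$ with $u\in M$. Then $mj=\ell_{mx_i}(u)$. So $\Gamma(mj)=\Gamma(u)$ if $i\in\tau(m)$, and $\Gamma(mj)=\{0\}$ otherwise. The claim follows.

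Define a relation $\theta_k$ on $M$ as follows: $(m,m')\in\theta_k$ if $\Gamma(m)=\Gamma(m')$, or if $m,m'\in M_k$ and $\tau(m)=\tau(m')$. Since $M_k$ is a union of orbits, $\theta_k$ is an equivalence relation. We verify that it is a congruence. Right multiplication maps orbits to orbits. So consider $m,m'\in M_k$ with $\tau(m)=\tau(m')$, and let $s\in S$. If $s\in J$, then $(ms,m's)\in\theta_k$ by \eqref{eq:pattern}. If $s\in T$, then $ms,m's\in M_k$. Furthermore, \eqref{eq:pattern} applied to the elements $sx_ia\in J$ shows that $\tau(ms)=\tau(m's)$. So again $(ms,m's)\in\theta_k$.

Clearly $\theta_1\subseteq\theta_2\subseteq\cdots$. Choose $m_k\in M_{k+1}\setminus M_k$ for each $k$. As $\tau$ takes only finitely many values, there are arbitrarily large $k<l$ with $\tau(m_k)=\tau(m_l)$. Then $(m_k,m_l)\in\theta_{l+1}$. On the other hand $m_k\in M_l$ and $m_l\notin M_l$, so $(m_k,m_l)\notin\theta_l$. Hence the chain does not stabilize. This contradicts the ascending chain condition on the congruences of $M$.
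\end{proof}

Theorem~\ref{thmC} follows at once. The next example shows that the chain condition on right ideals does not suffice, even if there are no non-trivial subgroups.

\begin{example}
The ordinals below $\omega^\omega$ form a monoid under ordinal addition. Its right ideals are the sets $\{\gamma\mid\gamma\geq\alpha\}$, so they satisfy the ascending chain condition. This monoid is left cancellative and it is not finitely generated. Since $\omega^n+\omega^{n+1}=\omega^{n+1}$ for all $n$, it admits no non-zero homomorphism to $\N$.
\end{example}

\section{Algebraic structure of the semigroup algebra}\label{sec:algebra}

In this section we prove Theorem~\ref{thmD}. For a semigroup $S$ with zero, $K_0[S]$ denotes the contracted semigroup algebra, in which the zero of $S$ is identified with the zero of the algebra. If $J$ is an ideal of $S$, then $K_0[S]/K_0[J]\cong K_0[S/J]$.

We call an algebra, possibly without identity, a PI-algebra if it satisfies a polynomial identity. As in \cite[Section~5]{CJVV}, we use two facts. First, an algebra $R$ is a PI-algebra if it has an ideal $I$ such that $I$ and $R/I$ are PI-algebras. Second, by a result of Rowen \cite{Rowen} (see \cite{Kepczyk} for a more general one), a finite sum of right ideals that are PI-algebras is a PI-algebra. In \cite{CJVV} the one-sided ideals that are added up are commutative. Here their role is played by the right ideals generated by critical elements.

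\begin{lemma}\label{lem:layer}
Let $S$ be a right noetherian monoid with zero, and let $a\neq0$ be a critical element with a finite $\mathcal{R}$-class. Then $K_0[aS]$ is a PI-algebra.
\end{lemma}

\begin{proof}
Put $M=aS$ and $\E=\E(a)$. If $f$ is a unit of $\E$, then $f(a)S=aS$. So $f(a)$ lies in the $\mathcal{R}$-class of $a$. As $f$ is determined by $f(a)$, the group $\U(\E)$ is finite. By Lemma~\ref{lem:endo} and Theorem~\ref{thm:cancellative}, $\E$ embeds in an abelian-by-finite group. Hence $K[\E]$ embeds in a matrix algebra over a commutative algebra, and thus it satisfies a multilinear identity $p(z_1,\ldots,z_d)$.

The algebra $K[\E]$ acts linearly on $K_0[M]$. For $c\in M$, the map $\ell_c$ is zero or belongs to $\E$. So left multiplication by any element of $K_0[M]$ acts on $K_0[M]$ in the same way as some element of $K[\E]$. It follows that $K_0[M]$ satisfies the identity $p(z_1,\ldots,z_d)z_{d+1}$.
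\end{proof}

\begin{theorem}\label{thm:PI}
Let $S$ be a right noetherian semigroup with finite $\mathcal{R}$-classes. Then $K[S]$ is a finitely generated PI-algebra. In particular, it has finite Gelfand-Kirillov dimension.
\end{theorem}

\begin{proof}
Adjoin a new identity and a new zero to $S$, and call the resulting monoid $S'$. It is right noetherian, its $\mathcal{R}$-classes are finite, and $K[S]\subseteq K_0[S']$. Rees quotients of $S'$ inherit the first two properties.

We construct a chain of ideals of $S'$. Put $I_0=\{0\}$. If $I_k\neq S'$, let $I_{k+1}$ be the ideal that contains $I_k$ and for which $I_{k+1}/I_k$ is the ideal of critical elements of $S'/I_k$. By Lemma~\ref{lem:critical}, $I_k\subsetneq I_{k+1}$. Because of the ascending chain condition, we arrive at a finite chain
\[
\{0\}=I_0\subsetneq I_1\subsetneq\cdots\subsetneq I_n=S'.
\]
Each factor $I_{k+1}/I_k$ is a finite union of principal right ideals of $S'/I_k$ that are generated by non-zero critical elements. By Lemma~\ref{lem:layer}, $K_0[I_{k+1}/I_k]$ is then a finite sum of right ideals that are PI-algebras. So it is a PI-algebra. Hence $K_0[S']$, and thus also $K[S]$, is a PI-algebra.

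By Theorem~\ref{thm:hotzel}, $K[S]$ is finitely generated. Finitely generated PI-algebras have finite Gelfand-Kirillov dimension, by a theorem of Berele \cite{Berele}.
\end{proof}

The assumption on the $\mathcal{R}$-classes cannot be omitted. Indeed, the group algebra of the integral Heisenberg group is Noetherian, but it is not a PI-algebra.

Recall that an algebra is \emph{representable} if it embeds in a matrix algebra over a field. Anan'in \cite{Ananin} showed that finitely generated right (or left) Noetherian PI-algebras over a field are representable.

\begin{corollary}\label{cor:graded}
Let $R=K\langle x_1,\ldots,x_n\rangle/I$, where the ideal $I$ is generated by a set of non-empty words and of differences $u-u'$ of words of equal length. If $R$ is right or left Noetherian, then $R$ is a representable PI-algebra of finite Gelfand-Kirillov dimension.
\end{corollary}

\begin{proof}
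By symmetry we may assume that $R$ is right Noetherian. We have $R=K_0[S]$, where $S$ is the monoid with zero defined by the same presentation. As $K[S]\cong R\times K$ is right Noetherian, $S$ is right noetherian. Each non-zero element of $S$ has a well-defined length. So, if $s=stt'\neq0$, then $t=t'=1$. Hence the $\mathcal{R}$-classes of $S$ are singletons. The result now follows from Theorem~\ref{thm:PI} and from \cite{Ananin}.
\end{proof}

This completes the proof of Theorem~\ref{thmD}. In particular, let $X$ be a finite set, let $r\colon X^2\to X^2$ be any map, and consider the algebra with generators $X$ and relations $xy=zu$ whenever $r(x,y)=(z,u)$. If this algebra is Noetherian on one side, then it is a PI-algebra of finite Gelfand-Kirillov dimension, whether or not $r$ satisfies the Yang-Baxter equation.

\end{document}
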